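\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\def\cA{\mathcal{A}}\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}\def\cI{\mathcal{I}}
\def\cJ{\mathcal{J}}\def\cL{\mathcal{L}}\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}\def\cX{\mathcal{X}}
\def\fM{\mathfrak{M}}\def\fB{\mathfrak{B}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\md}[1]{\,(#1)}

\begin{document}

\title{Bounded gaps between primes with a missing decimal digit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $a_0$ be a decimal digit and $m\ge2$. We prove that there are infinitely
many strings of $m$ consecutive primes, each string lying in an interval of
length $e^{Cm}$, in which no prime contains the digit $a_0$. We also show that
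every large even integer is the sum of a prime without this digit and an almost
prime. Both results come from a Bombieri--Vinogradov theorem for a minorant of
the primes that omit $a_0$. A level of distribution for missing-digit primes was
previously available only in very large bases.

\medskip\noindent
MSC (2020): 11N05 (Primary), 11A63, 11N36.
\end{abstract}

\section{Introduction}

Maynard \cite{M2} proved that, for any digit $a_0$, infinitely many primes have
no $a_0$ in their decimal expansion. He had shown earlier \cite{M1}, as had Tao
independently, that for each $m$ there are infinitely many intervals of bounded
length containing $m$ primes. One may ask whether the two properties can be
imposed together.

The sieve of \cite{M1} needs a positive level of distribution. Nath \cite{Nath}
obtained the level $X^{1/3-\delta}$ for primes with a missing digit when the base
is large in terms of $\delta$; he indicates a base of about $10^{632}$ for
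$\delta=1/100$. The three primes theorem of Leng and Sawhney \cite{LS} also
requires a large base. For small bases, Karwatowski \cite{Kar} extended
Maynard's count to every base from $10$ onwards, and Huang \cite{Huang} has
recently found arithmetic progressions among these primes. The common
differences there are not bounded. As far as we know, neither bounded gaps nor
any positive level of distribution has been obtained in base $10$. We prove the
following.

\begin{theorem}\label{T1}
There is an absolute constant $C$ with this property. For every digit $a_0$ and
every $m\ge2$ there are infinitely many strings $p_1<\dots<p_m$ of consecutive
primes such that no $p_i$ has the decimal digit $a_0$ and
\[
p_m-p_1\le e^{Cm}.
\]
The number of such strings of $K$-digit primes is $9^{K+o(K)}$ as $K\to\infty$.
\end{theorem}

\begin{theorem}\label{T2}
There is an absolute constant $r$ such that, for every digit $a_0$, each large
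even integer is the sum of a prime without the digit $a_0$ and a product of at
most $r$ primes. There are also infinitely many primes $p$ without the digit
$a_0$ for which $p+2$ has at most $r$ prime factors.
\end{theorem}

We deduce both theorems from a distribution result for a lower bound sieve. To
state it, let $\cD=\{0,\dots,9\}\setminus\{a_0\}$, let $X=10^K$ be large, and put
\[
\cL=\log X,\qquad \cI=[X/10,X),\qquad
\cA=\Big\{\sum_{0\le i<K}n_i10^i:\ n_i\in\cD\Big\}.
\]
Thus $|\cA|=9^K$, and $\cA\cap\cI$ consists of the $K$-digit integers that omit
$a_0$. Let $\rho$ be the indicator function of the primes and $\tau$ the divisor
function. Let $\psi(n,y)$ be $1$ if $n$ is a positive integer with no prime
factor below $y$, and $0$ otherwise.

By an \emph{ending} of length $j\ge1$ we mean an integer
$h=\sum_{i<j}n_i10^i$ with all $n_i\in\cD$ and $(h,10)=1$. For an ending $h$ and
an arithmetic function $f$, write
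\[
\cA(h)=\{n\in\cA\cap\cI:\ n\equiv h\md{10^j}\},\qquad
\Theta_f(h)=\sum_{n\in\cA(h)}f(n).
\]

\begin{theorem}\label{T3}
There are absolute constants $\eta,\kappa>0$ and, for each large $X=10^K$, a real
function $\lambda$ supported on $\cI$, such that the following hold for every
fixed ending $h$.

\smallskip\noindent
{\rm(i)} For all $n$, $\lambda(n)\le\rho(n)$ and $\lambda(n)\ll\psi(n,X^{1/16})$.

\smallskip\noindent
{\rm(ii)} $\Theta_\lambda(h)=\frac52(\kappa+o(1))|\cA(h)|\cL^{-1}$.

\smallskip\noindent
{\rm(iii)} For every $A\ge1$,
\begin{equation}\label{BV}
\sum_{\substack{q\le X^\eta\\(q,10)=1}}\tau(q)^A\max_{(c,q)=1}
\Big|\sum_{\substack{n\in\cA(h)\\ n\equiv c\md q}}\lambda(n)
-\frac{\Theta_\lambda(h)}{\phi(q)}\Big|\ll|\cA|\cL^{-A}.
\end{equation}
\end{theorem}

For primes in short intervals, theorems of this shape are due to Kumchev
\cite{Kum} and to Baker and Harman \cite{BH}. Minorants have been used in the
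sieve of \cite{M1} by Baker and Irving \cite{BI} and by Alweiss and Luo
\cite{AL}, among others. Our $\lambda$ is essentially the minorant of \cite{M2}.
From that paper we take three Fourier estimates (Lemma \ref{Lmay}) and a
numerical integration (Lemma \ref{Lnum}). The resulting $\eta$ is very small, and
we do not compute $C$ or $r$.

The difficulty lies in the Type II sums. At a frequency close to a fraction
with denominator $d$, the bilinear estimate of \cite{M2} saves only a small power
of $d$. This cannot pay for moduli as large as $X^\eta$ unless $d$ is itself a
power of $X$. We therefore enlarge the major arcs to denominators $X^{1/100}$
and treat them by a separate argument. Section 2 shows that the Fourier transform
of $\cA$ has small mass on these arcs. Section 3 combines this with a bilinear
bound that is averaged over all the moduli at once. Sections 4 and 5 construct
$\lambda$ and prove Theorem \ref{T3}, and sections 6 and 7 contain the
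applications.

Throughout, $e(x)=e^{2\pi ix}$, $\|x\|$ is the distance from $x$ to the nearest
integer, and $n\sim N$ means $N/10<n\le N$. The letter $p$ denotes a prime, and
$P^-(n)$ is the least prime factor of $n$, with $P^-(1)=X$. The constant $B$
depends only on $A$ and may change from line to line. Implied constants may
depend on $A$, on $j$, on the number $C_0$ of section 2, and in section 6 on $m$.

\section{Fourier Estimates}

When $U$ is a power of $10$, put
\[
F_U(\alpha)=\prod_{1\le10^i<U}\frac19\Big|\sum_{d\in\cD}e(10^id\alpha)\Big|,
\qquad F=F_X .
\]
Then $|\cA|F(\alpha)=|\sum_{n\in\cA}e(n\alpha)|$ and
$F_U(\alpha)-F_U(\alpha')\ll U|\alpha-\alpha'|$. Each factor is at most $1$, so
any of them may be dropped in an upper bound. Let $\cX$ be the set of fractions
$a/X$ modulo $1$, and let
\[
\cE=\{\alpha\in\cX:\ F(\alpha)\ge X^{-23/80}\}.
\]
Given sequences with $|u_m|,|v_n|\le1$, we write
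\begin{equation}\label{Sdef}
S(\alpha)=\sum_{m\sim M}\sum_{n\sim N}u_mv_ne(mn\alpha).
\end{equation}

\begin{lemma}[Maynard]\label{Lmay}
There is an absolute constant $\gamma\in(0,1)$ for which the following hold.

\smallskip\noindent
{\rm(i)} $\int_0^1F_U(\alpha)\,d\alpha\ll U^{-50/77}$.

\smallskip\noindent
{\rm(ii)} $\sum_{\alpha\in\cX\setminus\cE}F(\alpha)^2\ll X^{-\gamma}$.

\smallskip\noindent
{\rm(iii)} Suppose that $X^{9/25}\le N\le X^{17/40}$, $MN\le1000X$,
$1\le D\le X^{1/2}$ and $E\le100X^{1/2}/D$, with $E=0$ or $E\ge1/X$. Let
$\cF(D,E)$ be the set of $\alpha\in\cX$ of the form $s/d+\beta$ with $(s,d)=1$,
$d\asymp D$, $X|\beta|\asymp E$. Then
\[
\sum_{\alpha\in\cE\cap\cF(D,E)}F(\alpha)|S(\alpha)|\ll X\cL^{O(1)}(D+E)^{-\gamma}.
\]
\end{lemma}

\begin{proof}
Parts (i) and (iii) are \cite[Lemmas 10.3 and 13.1]{M2}. By
\cite[Lemma 10.4]{M2}, the number of $\alpha\in\cX$ with $F(\alpha)\sim1/V$ is
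$O(V^{235/154}X^{59/433})$. Multiply by $V^{-2}$ and sum over powers of ten
$V\gg X^{23/80}$. This gives (ii), because
$\frac{59}{433}<\frac{23}{80}\big(2-\frac{235}{154}\big)$.
\end{proof}

The next lemma is a form of the large sieve bound \cite[Lemma 10.5]{M2}.

\begin{lemma}\label{Lls}
If each interval of length $1/U$ modulo $1$ contains at most $\nu$ of the points
$\alpha_1,\alpha_2,\dots$, then $\sum_iF_U(\alpha_i)\ll\nu U^{27/77}$.
\end{lemma}

\begin{proof}
Let $G$ be the product defining $F_U$, without the absolute values. The product
rule gives $|G'|\ll\sum_{10^i<U}10^iF_{10^i}$, so $\int_0^1|G'|\ll U^{27/77}$ by
Lemma \ref{Lmay}(i). On an interval $I$ of length $1/U$ we have
$\sup_I|G|\le U\int_I|G|+\int_I|G'|$. Now sum over $U$ such intervals.
\end{proof}

Put $Z=X^{1/100}$. For $1\le H\le Z$, let $\fM(H)$ be the set of $\alpha\in\cX$
that can be written as
\[
\alpha=\frac sd+\beta,\qquad (s,d)=1,\qquad \hgt(\alpha):=d(1+X|\beta|)\le H .
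\]
The fraction $s/d$ is unique modulo $1$. Lemma \ref{Lls} alone would bound the
sum of $F$ over $\fM(H)$ by about $H^{54/77}$, whereas we need an exponent below
$\frac12$. We gain by testing one fraction against two blocks of digits; compare
\cite[Lemma 10.7]{M2}.

\begin{lemma}\label{Lmass}
For $1\le H\le Z$ we have $\sum_{\alpha\in\fM(H)}F(\alpha)\ll H^{2/5}$.
\end{lemma}

\begin{proof}
Write $d=d_1d_2$, where $(d_1,10)=1$ and $d_2$ divides a power of $10$. Then
$s/d\equiv s_1/d_1+s_2/d_2\pmod1$ with $(s_i,d_i)=1$. Fix $d_2$, and suppose that
$D\le d_1<2D$ and $E\le1+X|\beta|<2E$, where $D,E$ are powers of $2$. There are
$O((\log2H)^4)$ such classes, and $Dd_2E\le H$ in each.

Let $U_1,U_2,U_3$ be the largest powers of $10$ not exceeding $d_2,D^2,E$
respectively, and let $V=10^{\lceil\log_2H\rceil}$. Then $d_2\mid V$ and
$VU_2^2\le X^{1/10}$. Keeping four disjoint blocks of digits, we get
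\[
F(\alpha)\le F_{U_1}(\alpha)\,F_{U_2}(V\alpha)\,F_{U_2}(VU_2\alpha)\,
F_{U_3}(X\alpha/U_3).
\]
Replacing $\alpha$ by $s/d$ in the first three factors costs $O(X^{-1/2})$. As
$|\fM(H)|\ll H^2$, the total cost is $O(1)$. The two middle factors then become
$F_{U_2}(Vs_1/d_1)$ and $F_{U_2}(VU_2s_1/d_1)$.

For fixed $s/d$, the integer $X\alpha$ lies in an interval of length $O(E)$, so
the last factor sums to $O(E^{27/77})$ by Lemma \ref{Lls}. For fixed $s_1/d_1$,
the same lemma shows that the first factor sums over $s_2$ to $O(d_2^{27/77})$.
Multiplication by a power of $10$ permutes the reduced residues modulo $d_1$. By
Cauchy's inequality and the classical large sieve, the product of the middle
factors therefore sums to at most
\[
\sum_{d_1<2D}\ \sum_{(s_1,d_1)=1}F_{U_2}(s_1/d_1)^2
\ll(U_2+D^2)U_2^{-\log9/\log10}\ll D^{1/10}.
\]
Each class thus contributes $O(H^{27/77})$, and $27/77<2/5$.
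\end{proof}

We shall compare $\cA$ with an average of its own translates. This lets us use
arbitrary coefficients in the Type II sums, as in the framework of Ford and
Maynard \cite{FM}. Let $Y=10^J$ satisfy $\cL\le Y\le\cL^{C_0}$, with $C_0$ fixed.
The constant $B$ will never depend on $C_0$. Put $T=X/Y^2$ and
\[
g(n)=\frac1T\sum_{0\le t<T}1_{\cA}(n-Yt),\qquad
w(n)=1_{\cI}(n)\big(1_{\cA}(n)-g(n)\big).
\]
For $n\in\cI$, all the numbers $n-Yt$ lie in $[0,X)$. Fourier inversion modulo
$X$ gives
\begin{equation}\label{four}
w(n)=\frac{|\cA|}X\sum_{\alpha\in\cX}\xi(\alpha)e(n\alpha)\qquad(n\in\cI),
\end{equation}
where
\begin{equation}\label{xi}
|\xi(\alpha)|=F(\alpha)\Big|1-\frac1T\sum_{0\le t<T}e(-Yt\alpha)\Big|
\ll F(\alpha)\min(1,T\|Y\alpha\|).
\end{equation}

\begin{lemma}\label{Lsmall}
We have $\xi(\alpha)\ll Y^{-3/4}$ for $\alpha\in\fM(Y^{1/4})$, and
\begin{equation}\label{mass}
\sum_{\alpha\in\fM(Z)}|\xi(\alpha)|\hgt(\alpha)^{-9/20}\ll Y^{-1/80}.
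\end{equation}
\end{lemma}

\begin{proof}
Let $\alpha=s/d+\beta\in\fM(Y^{1/4})$. If $d$ divides a power of $10$, then
$d\mid Y$, since $d\le Y^{1/4}<2^J$. In this case
$T\|Y\alpha\|\le TY|\beta|\le Y^{-3/4}$.

Otherwise $\|10^i\alpha\|\ge1/(2d)$ whenever $10^i\le X^{1/2}$. Note that
$\|10x\|=10\|x\|$ for $\|x\|\le1/20$. Hence any $\lceil\log_{10}d\rceil+1$
consecutive values of $i$ in this range include one with
$\|10^i\alpha\|\ge1/20$. As $\cD$ contains two consecutive digits, the
corresponding factor of $F(\alpha)$ is at most $(7+2\cos(\pi/20))/9<1$. There are
$\gg\cL/\log\cL$ such factors, so $F(\alpha)\ll Y^{-1}$.

It follows that $\fM(Y^{1/4})$, which has $O(Y^{1/2})$ elements, contributes
$O(Y^{-1/4})$ to \eqref{mass}. By Lemma \ref{Lmass}, the terms with
$\hgt(\alpha)\sim H$ contribute $O(H^{-1/20})$. Summing over the ranges with
$H\ge Y^{1/4}$ completes the proof.
\end{proof}

\section{Type I and Type II Sums}

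From now on
\[
\eta=\gamma/2000,\qquad Q=X^{2\eta},\qquad \Delta=|\cA|Y^{-1/200}.
\]
In this section and the next, $\max_c$ is taken over all residue classes unless
a restriction is shown.

\begin{lemma}\label{LI}
We have
\[
\sum_{q\le X^{3/5}}\tau(q)^A\max_c\Big|\sum_{n\equiv c\md q}w(n)\Big|
\ll\Delta\cL^B.
\]
\end{lemma}

\begin{proof}
Insert \eqref{four}. Given $q$ and $\alpha$, let $s/d$ be a nearest fraction with
denominator $q$, reduced to lowest terms, and write $\alpha=s/d+\beta$. Then
\[
\sum_{\substack{n\in\cI\\ n\equiv c\md q}}e(n\alpha)
\ll\min\Big(\frac Xq,\frac1{\|q\alpha\|}\Big)\ll\frac X{q(1+X|\beta|)}.
\]
The sum of $\tau(q)^A/q$ over the multiples $q\le X^{3/5}$ of $d$ is
$O(\tau(d)^A\cL^B/d)$. Let $\Sigma(D,E)$ be the sum of $|\xi(\alpha)|$ over all
pairs $(s/d,\alpha)$ with $D\le d<2D$ and $E\le1+X|\beta|<2E$. After a dyadic
subdivision it suffices to prove that
\begin{equation}\label{DE}
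\frac{\Sigma(D,E)}{DE}\max_{d<2D}\tau(d)^A\ll Y^{-1/200}
\qquad(1\le D\le X^{3/5},\ 1\le E\le X).
\end{equation}
If $4DE\le Y^{1/4}$, then $\Sigma(D,E)\ll D^2EY^{-3/4}$ by Lemma \ref{Lsmall},
and \eqref{DE} follows.

For the other ranges we use two bounds. First fix $s/d$, and use
$F(\alpha)\le F_U(X\alpha/U)$ with $U\asymp E$. Lemma \ref{Lls} gives
$\Sigma(D,E)\ll D^2E^{27/77}$. Secondly, write
$\alpha=(\lfloor Xs/d\rfloor+i)/X$ with $i\ll E$, and fix $i$. Let $U$ be the
largest power of $10$ not exceeding $\min(D^2,X)$. An interval of length $1/U$
contains $O(D^2/U)$ of these points, so Lemma \ref{Lls} gives
$\Sigma(D,E)\ll E(D^{54/77}+D^2X^{-50/77})$. Since $X\ge D^{5/3}$, we obtain
\[
\frac{\Sigma(D,E)}{DE}\ll\min\big(DE^{-50/77},\,D^{-19/231}\big)
\ll(DE)^{-19/693}.
\]
In the last step we use the first bound if $D\le E^{1/2}$ and the second if not.
The left side of \eqref{DE} is thus $O((DE)^{-1/40})$, which is $O(Y^{-1/160})$
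when $4DE>Y^{1/4}$.
\end{proof}

We separate variables by the following standard device.

\begin{lemma}\label{Lsep}
Let $U,V$ be real functions on the integers in $[1,X]$. The indicator function
of $U(m)\le V(n)$, or of $U(m)<V(n)$, has the form
$\int_0^1u_m(t)v_n(t)k(t)\,dt$, where $|u_m(t)|=|v_n(t)|=1$ and
$\int_0^1|k|\ll\cL$.
\end{lemma}

\begin{proof}
Together $U$ and $V$ take at most $2X$ values. Replacing each value by its rank,
we may assume that they are integers in $[1,2X]$. Take $u_m(t)=e(-tU(m))$,
$v_n(t)=e(tV(n))$ and $k(t)=\sum_{0\le i\le2X}e(-it)$. For the strict inequality,
omit the term $i=0$.
\end{proof}

The next lemma handles the enlarged major arcs. The sum over the moduli costs
only logarithmic and divisor factors.

\begin{lemma}\label{Lmaj}
Let $X^{9/25}\le N\le X^{17/40}$ and $MN\asymp X$. For
$\alpha=s/d+\beta\in\fM(Z)$ we have
\[
\cT(\alpha):=\sum_{q\le Q}\frac{\tau(q)^A}q\sum_{r\bmod q}
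\Big|S\Big(\alpha+\frac rq\Big)\Big|\ll X\cL^B\tau(d)^B\hgt(\alpha)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $\Phi$ be a multiple of a Fej\'er kernel, with $\Phi\ge1$ on $[0,1]$ and with
Fourier transform supported in $[-1,1]$. By Poisson summation,
$\sum_m\Phi(m/M)e(mx)$ is $O(M)$, and it vanishes unless $\|x\|\le1/M$.

Replace the absolute values in $\cT(\alpha)$ by unimodular coefficients and bring
the sum over $m$ to the outside. Apply Cauchy's inequality and insert
$\Phi(m/M)$. This gives
\begin{equation}\label{disp}
\cT(\alpha)^2\ll M^2\sum_{n_1,n_2\sim N}\ \sum_{q_1,q_2\le Q}
\tau(q_1)^A\tau(q_2)^A\,\Pi ,
\end{equation}
where $\Pi$ is the proportion of pairs $r_1\bmod q_1$, $r_2\bmod q_2$ for which
\[
\Big\|\Big(\frac{n_1r_1}{q_1}-\frac{n_2r_2}{q_2}+\frac{(n_1-n_2)s}d\Big)
+(n_1-n_2)\beta\Big\|\le\frac1M.
\]
The rational number in the large parentheses has denominator at most
$Q^2Z\le X^{1/50}$. Both $|(n_1-n_2)\beta|$ and $1/M$ are less than $X^{-1/2}$.
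So that rational number must be an integer, and then $|(n_1-n_2)\beta|\le1/M$.
Writing $E=1+X|\beta|$, we see that $\Pi=0$ unless $n_1-n_2\ll N/E$.

Put
\[
q_i'=\frac{q_i}{(q_i,n_i)},\qquad l=[q_1',q_2'],\qquad d'=\frac d{(d,n_1-n_2)}.
\]
As $r_1$ and $r_2$ vary, $n_1r_1/q_1-n_2r_2/q_2$ is uniformly distributed over the
multiples of $1/l$ modulo $1$. Hence $\Pi\le1/l$, and $\Pi=0$ unless $d'\mid l$.
Each $q_i$ is a divisor of $l$ times a divisor of $n_i$. The inner sum in
\eqref{disp} is therefore at most
\[
\big(\tau(n_1)\tau(n_2)\big)^{A+1}\sum_{\substack{l\le Q^2\\ d'\mid l}}
\frac{\tau(l)^{2A+2}}l
\ll\big(\tau(n_1)^{2A+2}+\tau(n_2)^{2A+2}\big)\tau(d)^B\cL^B\,
\frac{(d,n_1-n_2)}d .
\]
By symmetry we need only consider the term $\tau(n_1)^{2A+2}$. For fixed $n_1$,
\[
\sum_{n_2-n_1\ll N/E}(d,n_1-n_2)\ll\sum_{b\mid d}b\Big(\frac N{Eb}+1\Big)
\ll\frac{\tau(d)N}E,
\]
because $dE\le Z\le N$. Summing over $n_1$, we obtain
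$\cT(\alpha)^2\ll M^2N^2\cL^B\tau(d)^B(dE)^{-1}$, as required.
\end{proof}

\begin{lemma}\label{LII}
Let $X^{9/25}\le N\le X^{17/40}$ and $|u_m|,|v_n|\le1$. Then
\[
\sum_{q\le Q}\tau(q)^A\max_c
\Big|\sum_{\substack{m\sim M,\ n\sim N\\ mn\equiv c\md q}}u_mv_nw(mn)\Big|
\ll\Delta\cL^B.
\]
\end{lemma}

\begin{proof}
The sums vanish unless $X/10\le MN\le100X$. Insert \eqref{four}, and remove the
conditions $X/(10m)\le n$ and $n<X/m$ by Lemma \ref{Lsep}. This costs a factor
$O(\cL^2)$, and the new coefficients do not depend on $q$ or $c$. Let
$S_{q,c}(\alpha)$ be the sum \eqref{Sdef} restricted to $mn\equiv c\md q$. It is
enough to show that
\begin{equation}\label{goal}
\sum_{q\le Q}\tau(q)^A\max_c\sum_{\alpha\in\cX}|\xi(\alpha)S_{q,c}(\alpha)|
\ll X\cL^BY^{-1/200}.
\end{equation}

\smallskip\noindent
\emph{Case 1: $\alpha\in\fM(Z)$.} We have
$|S_{q,c}(\alpha)|\le q^{-1}\sum_{r\bmod q}|S(\alpha+r/q)|$ and
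$\tau(d)^B\ll\hgt(\alpha)^{1/20}$. By Lemma \ref{Lmaj} and \eqref{mass}, these
$\alpha$ contribute at most
\[
\sum_{\alpha\in\fM(Z)}|\xi(\alpha)|\cT(\alpha)\ll X\cL^BY^{-1/80}.
\]

\smallskip\noindent
\emph{Case 2: $\alpha\notin\fM(Z)$.} Splitting $m$ and $n$ into residue classes,
we write $S_{q,c}$ as a sum of at most $q^2$ sums of the form \eqref{Sdef}. For
each of these, Parseval's identity gives
$\sum_{\alpha\in\cX}|S(\alpha)|^2\ll X^2\cL^3$. Hence, by Lemma \ref{Lmay}(ii),
\[
\sum_{\alpha\in\cX\setminus\cE}F(\alpha)|S(\alpha)|\ll X^{1-\gamma/2}\cL^{3/2}.
\]
For $\alpha\in\cE\setminus\fM(Z)$, Dirichlet's theorem gives $\alpha=s/d+\beta$
with $d\le X^{1/2}$ and $X|\beta|\le X^{1/2}/d$. Here $X|\beta|$ is either $0$ or
at least $1/d$. Also $d+X|\beta|>Z^{1/2}$, since $d(1+X|\beta|)>Z$. These
$\alpha$ are thus covered by $O(\cL^2)$ sets $\cF(D,E)$ with $D+E\gg X^{1/200}$,
and Lemma \ref{Lmay}(iii) applies to each of them. Case 2 therefore contributes
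\[
\ll Q^3X^{1-\gamma/200+o(1)}\ll X^{1-\gamma/1000}
\]
to \eqref{goal}, which is acceptable.
\end{proof}

\section{Sieve Estimates}

For an arithmetic function $f$, put
\[
\|f\|_*=\sum_{q\le Q}\tau(q)^A\max_c\Big|\sum_{n\equiv c\md q}f(n)w(n)\Big|.
\]
Borrowing a term from \cite{BH}, we call $f$ \emph{regular} if
$\|f\|_*\ll\Delta\cL^B$ for every $A$ and every $Y$ as in section 2. Since
$\|\cdot\|_*$ is a seminorm, a bounded linear combination of regular functions is
regular. Only the values of $f$ on $\cI$ matter.

Let $\epsilon>0$ be a sufficiently small absolute constant. As in \cite{M2}, put
\[
\theta_1=\tfrac9{25}+2\epsilon,\qquad\theta_2=\tfrac{17}{40}-2\epsilon,\qquad
z=X^{\theta_2-\theta_1}>X^{1/16},
\]
and let
\[
\cJ=[X^{\theta_1},X^{\theta_2}]\cup[X^{1-\theta_2},X^{1-\theta_1}].
\]

\begin{lemma}\label{Lbil}
Let $f(l)=\sum_{mn=l,\ n\in\cJ}u_mv_n$, where $u_m,v_n\ll1$. The summation may be
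restricted by $O(1)$ conditions of the form $U(m)\le V(n)$ or $U(m)<V(n)$. Then
$f$ is regular.
\end{lemma}

\begin{proof}
Remove the extra conditions by Lemma \ref{Lsep}, and split into ranges $m\sim M$,
$n\sim N$. If $mn\in\cI$ and $n\in\cJ$, then one of $m,n$ lies in
$[X^{\theta_1}/10,X^{\theta_2}]$. So Lemma \ref{LII} applies, possibly with the
variables interchanged.
\end{proof}

The following is a weighted version of Harman's fundamental theorem
\cite[Theorem 3.1]{Har}.

\begin{lemma}\label{Lfund}
Let $u_m\ll\psi(m,z)$ be supported on $m\le X^{1-\theta_1}$. Then
$f(l)=\sum_{mn=l}u_m\psi(n,z)$ is regular.
\end{lemma}

\begin{proof}
Lemma \ref{Lbil} deals with $m\in\cJ$. Treat separately the ranges
$m<X^{\theta_1}$ and $X^{\theta_2}<m<X^{1-\theta_2}$, and let $G$ be the upper
endpoint of the range. In both cases $[G,Gz]\subset\cJ$.

Let $P$ be the product of the primes below $z$, so that
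$\psi(n,z)=\sum_{d\mid(n,P)}\mu(d)$. When $md\ge G$, multiply $m$ by the prime
factors of $d$ in decreasing order, and stop when the product first reaches $G$.
Summing over the remaining factors, we obtain
\[
\psi(n,z)=\sum_{\substack{d\mid(n,P)\\ md<G}}\mu(d)
+\sum_{\substack{d\mid(n,P),\ d>1\\ md/P^-(d)<G\le md}}
\mu(d)\,\psi\Big(\frac nd,P^-(d)\Big).
\]
The product $k=md$ determines $m$ and $d$, so its coefficient is bounded in each
of the two sums.

In the second sum $k\in[G,Gz]$, and the last factor imposes the single condition
$P^-(k)\le P^-(l/k)$. This part is regular by Lemma \ref{Lbil}.

The first sum contributes $\sum_{k\mid l,\ k<G}u_k'$ to $f(l)$, with $u_k'\ll1$.
The conditions $k\mid l$ and $l\equiv c\md q$ define at most one class modulo
$[k,q]$, and $[k,q]\le GQ\le X^{3/5}$. An integer $q'$ equals $[k,q]$ for at most
$\tau(q')^2$ pairs. So this part is regular by Lemma \ref{LI}, with $A+2$ in place
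of $A$.
\end{proof}

If $n\in\cI$ and $\psi(n,z)=1$, write $n=p_1\cdots p_t$ with
$p_1\ge\dots\ge p_t$, and put $x_i=\log p_i/\cL$. Here $t\le15$. We call $f$
\emph{polyhedral} if it is supported on such $n$, and $f(n)$ depends only on $t$
and on the signs ($+$, $0$ or $-$) of finitely many affine forms in
$x_1,\dots,x_t$. The forms, and the value of $f$ for each pattern of signs, must
be independent of $X$.

\begin{lemma}\label{Lpoly}
A polyhedral function supported on integers with a divisor in $\cJ$ is regular.
\end{lemma}

\begin{proof}
Add to the list of forms all the $x_i-x_{i+1}$, and all the differences between a
subsum of the $x_i$ and one of $\theta_1,\theta_2,1-\theta_2,1-\theta_1$. We may
suppose that $f$ is the indicator function of one value of $t$ and one pattern of
signs. There is then a fixed set of indices for which the product of the
corresponding $p_i$ lies in $\cJ$. Take this product as one variable and the
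product of the other $p_i$ as the second. Each form is a function of the first
variable plus a function of the second, so Lemma \ref{Lbil} applies.
\end{proof}

\begin{lemma}\label{Lpnt}
Let $f$ be polyhedral. There is a constant $\delta(f)$ such that, uniformly for
intervals $I\subset\cI$ of length $X/Y$,
\begin{equation}\label{dens}
\sum_{n\in I}f(n)=(\delta(f)+o(1))\frac X{Y\cL}.
\end{equation}
Moreover, for any $A$ and $A'$, with $I$ now running over all intervals,
\begin{equation}\label{BVf}
\sum_{q\le X^{1/50}}\tau(q)^A\max_{I}\max_{(c,q)=1}
\Big|\sum_{\substack{n\in I\\ n\equiv c\md q}}f(n)
-\frac1{\phi(q)}\sum_{n\in I}f(n)\Big|\ll_{A'}X\cL^{-A'}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $t$ and $k=p_2\cdots p_t$, and sum over $p_1$.

For \eqref{dens}, replace $x_1$ by $1-x_2-\dots-x_t$ in each form, which changes
the form by $O(1/\cL)$. Multiples of $x_1+\dots+x_t-1$ have constant sign on
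$\cI$. The other signs are unchanged unless $(x_2,\dots,x_t)$ is within
$O(1/\cL)$ of one of finitely many hyperplanes, and those terms contribute
$o(X/(Y\cL))$. The prime number theorem, with its classical error term, now gives
\eqref{dens}. The constant $\delta(f)$ is the sum over $t$ of the integrals of the
limiting values of $f$ against $dx_2\cdots dx_t/(x_1\cdots x_t)$.

For \eqref{BVf}, note that $(k,q)=1$ since $q<z$. The prime $p_1$ runs over $O(1)$
subintervals of $[z,X/k]$, on each of which $f(kp_1)$ is constant. Also
$q\le(X/k)^{1/3}$. Apply the Bombieri--Vinogradov theorem to $p_1$ and sum over
$k$. The weight $\tau(q)^A$ is removed by Cauchy's inequality and the trivial
bound.
\end{proof}

We can now define the minorant. In the next two displays the primes satisfy
$X^{1/2}>p_1>p_2>p_3>p_4\ge z$, and $\cG$ is the set of pairs $(p_1,p_2)$ with
$p_1p_2^2<X^{1-\theta_1}$. For $n\in\cI$ we have $\rho(n)=\psi(n,X^{1/2})$. Apply
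Buchstab's identity twice, and twice more when $(p_1,p_2)\in\cG$. This gives
\begin{equation}\label{buch}
\begin{split}
\rho(n)={}&\psi(n,z)-\sum_{p_1}\psi\Big(\frac n{p_1},z\Big)
+\sum_{(p_1,p_2)\in\cG}\psi\Big(\frac n{p_1p_2},z\Big)\\
&-\sum_{\substack{(p_1,p_2)\in\cG\\ p_3}}\psi\Big(\frac n{p_1p_2p_3},z\Big)
+\sigma(n),
\end{split}
\end{equation}
where
\[
\sigma(n)=\sum_{(p_1,p_2)\notin\cG}\psi\Big(\frac n{p_1p_2},p_2\Big)
+\sum_{\substack{(p_1,p_2)\in\cG\\ p_3,\,p_4}}
\psi\Big(\frac n{p_1p_2p_3p_4},p_4\Big)\ge0.
\]
Let $\sigma_0(n)=\sigma(n)$ if $n\in\cI$ has no divisor in $\cJ$, and
$\sigma_0(n)=0$ otherwise. Define
\[
\lambda=\rho\,1_{\cI}-\sigma_0 .
\]
All these functions, restricted to $\cI$, are polyhedral. The first four terms on
the right of \eqref{buch} are regular by Lemma \ref{Lfund}, since
$p_1p_2p_3<p_1p_2^2$. The function $\sigma-\sigma_0$ is regular by Lemma
\ref{Lpoly}. Hence $\lambda$ is regular, and it satisfies Theorem \ref{T3}(i).

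\begin{lemma}[Maynard]\label{Lnum}
If $\epsilon$ is small enough, then $\delta(\sigma_0)<1$.
\end{lemma}

\begin{proof}
This is the numerical result of \cite[\S6]{M2}, where the decomposition
\eqref{buch} is carried out with the same $\theta_1$ and $\theta_2$. Some of the
terms of $\sigma$ are evaluated there, in each case because a product of prime
factors of $n$ lies in $\cJ$. All the others are discarded. Every term of
$\sigma_0$ is therefore among those discarded, apart from boundary terms of
density zero, such as $n=p_1p_2$ with $p_1,p_2\asymp X^{1/2}$. The total density
of the discarded terms is the sum of the nine integrals of that section, which is
shown there to be less than $0.996+O(\epsilon)$.
\end{proof}

We fix such an $\epsilon$. Then $\delta(\lambda)=1-\delta(\sigma_0)>0$, and we
take $\kappa=\delta(\lambda)$.

\section{Proof of Theorem \ref{T3}}

Parts (ii) and (iii) of the theorem are the case $f=\lambda$ of the following
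lemma.

\begin{lemma}\label{Lmain}
Let $h$ be a fixed ending. If $f$ is polyhedral and regular, then
\[
\Theta_f(h)=\tfrac52(\delta(f)+o(1))|\cA(h)|\cL^{-1},
\]
and \eqref{BV} holds with $f$ in place of $\lambda$. Furthermore,
\begin{equation}\label{BV1}
\sum_{\substack{q\le X^\eta\\(q,10)=1}}\tau(q)^A\max_c
\Big|\sum_{\substack{n\in\cA(h)\\ n\equiv c\md q}}1-\frac{|\cA(h)|}q\Big|
\ll|\cA|\cL^{-A}.
\end{equation}
\end{lemma}

\begin{proof}
Given $A$, take $B$ so large that $\|f\|_*\ll\Delta\cL^B$ and
$\sum_{q\le X}\tau(q)^A/\phi(q)\ll\cL^B$. Choose $Y\asymp\cL^{200(A+2B+2)}$. Then
$\|f\|_*\ll|\cA|\cL^{-A-B-2}$. For large $X$ we have $10^j\mid Y$ and
$10^jX^\eta\le Q$.

Let $q\le X^\eta$ with $(q,10)=1$, and let $(c,q)=1$. Put
$I_a=[a,a+X/Y)\cap\cI$. Since $1_\cA=g+w$ on $\cI$,
\begin{equation}\label{split}
\sum_{\substack{n\in\cA(h)\\ n\equiv c\md q}}f(n)
=\frac1T\sum_{\substack{a\in\cA\\ a\equiv h\md{10^j}}}\
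\sum_{\substack{n\in I_a\\ n\equiv a\md Y\\ n\equiv c\md q}}f(n)
+\sum_{\substack{n\equiv h\md{10^j}\\ n\equiv c\md q}}f(n)w(n).
\end{equation}
The last term, maximized over $c$ and summed over $q$ with weight $\tau(q)^A$, is
at most $\|f\|_*$. In the first term, $n$ lies in a reduced class modulo
$Yq\le X^{1/50}$. By \eqref{BVf} we may replace that term by $\Theta^*/\phi(q)$,
where
\[
\Theta^*=\frac1{T\phi(Y)}\sum_{\substack{a\in\cA\\ a\equiv h\md{10^j}}}\
\sum_{n\in I_a}f(n).
\]
The total weighted error is $O(|\cA|Y^2\cL^{-A'})$, which is
$O(|\cA|\cL^{-A-B-2})$ for large $A'$. The case $q=1$ shows that
$\Theta^*=\Theta_f(h)+O(|\cA|\cL^{-A-B-2})$. So we may replace $\Theta^*$ by
$\Theta_f(h)$, and \eqref{BV} follows for $f$.

It remains to evaluate $\Theta^*$. The interval $I_a$ has full length $X/Y$ when
$a\in\cI$ and $a<X-X/Y$. There are only $O(9^{K-J})=o(|\cA|)$ other $a\in\cA$ with
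$I_a$ non-empty. For each of them the inner sum is $O(X/(Y\cL))$, by \eqref{dens}
applied to $\psi(\cdot,z)$. Now $|\cA(h)|\gg|\cA|$, and
$X/(YT\phi(Y))=Y/\phi(Y)=\frac52$. Hence \eqref{dens} gives the stated
asymptotic formula.

For \eqref{BV1}, use \eqref{split} with $f=1$ and any $c$. The last term is
estimated by Lemma \ref{LI}, and the innermost sum in the first term is
$|I_a|/(Yq)+O(1)$. Comparison with the case $q=1$ finishes the proof as before.
\end{proof}

\section{Proof of Theorem \ref{T1}}

Put
\[
R=X^{\eta/3},\qquad W=\prod_{p\le\log\log\log X}p,\qquad
\fB=\frac{\phi(W)}W\log R .
\]

\begin{lemma}[Maynard]\label{Lwt}
Let $k$ be a large fixed integer. There are real numbers
$\omega_{\mathbf d}\ll_k\cL^k$, supported on the $\mathbf d=(d_1,\dots,d_k)$ for
which $d_1\cdots d_k$ is squarefree, coprime to $W$ and at most $R$, such that
\begin{align*}
\sideset{}{'}\sum_{\mathbf d,\mathbf e}
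\frac{\omega_{\mathbf d}\omega_{\mathbf e}}{\prod_l[d_l,e_l]}
&=(I_0+o(1))\fB^k,\\
\sideset{}{'}\sum_{\substack{\mathbf d,\mathbf e\\ d_i=e_i=1}}
\frac{\omega_{\mathbf d}\omega_{\mathbf e}}{\prod_l\phi([d_l,e_l])}
&=(J_i+o(1))\fB^{k+1}\qquad(1\le i\le k).
\end{align*}
Here the dash indicates that the $[d_l,e_l]$ are pairwise coprime, and the
positive constants $I_0,J_1,\dots,J_k$ satisfy
\[
J_1+\dots+J_k>(\log k-2\log\log k-3)I_0 .
\]
\end{lemma}

\begin{proof}
See \cite[Propositions 4.1 and 4.3]{M1}. The two sums are the main terms in the
proofs of Lemmas 5.1 and 5.2 there.
\end{proof}

\noindent
\emph{Proof of Theorem \ref{T1}.} Choose $k=e^{O(m)}$ large enough for Lemma
\ref{Lwt}, with
\begin{equation}\label{kch}
\tfrac13\kappa\eta(\log k-2\log\log k-3)>m .
\end{equation}
Let $j$ be the least integer with $9^{j-1}\ge k^2$, so that $10^j\le e^{Cm}$ for
an absolute constant $C$. There are at least $9^{j-1}$ endings of length $j$. For
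each prime $p\le k$ in turn, delete the endings in the least populated class
modulo $p$. The proportion that survives is at least
$\prod_{p\le k}(1-1/p)\ge1/k$. We can therefore choose distinct endings
$h_1,\dots,h_k$ that miss a residue class modulo every prime.

Put $L_i(n)=10^jn+h_i$ and $W'=W/10$. Choose a class $v$ modulo $W'$ with
$(L_i(v),W')=1$ for all $i$. Following Banks, Freiberg and Turnage-Butterbaugh
\cite{BFT}, we impose a further condition on $v$. To each integer
$b\in[0,10^j)$ other than the $h_i$, assign its own fixed prime $p_b>10^j$, and
require that $p_b\mid10^jv+b$. These primes divide $W'$ for large $X$. The two
conditions are compatible, since $L_i(v)\equiv h_i-b\not\equiv0\pmod{p_b}$.

Let $\cN$ be the set of $n$ with $L_1(n)\in\cA(h_1)$. No carry occurs in forming
$L_i(n)$, so each $L_i$ maps $\cN$ bijectively onto $\cA(h_i)$. Define
\[
\varpi(n)=\Big(\sum_{d_l\mid L_l(n)\ (1\le l\le k)}\omega_{\mathbf d}\Big)^2
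\]
for $n\in\cN$ with $n\equiv v\md{W'}$, and $\varpi(n)=0$ otherwise.

Expand the square. A prime that divides two of the $L_l(n)$ divides $W$, so only
pairs $\mathbf d,\mathbf e$ with the $[d_l,e_l]$ pairwise coprime contribute. Such
a pair confines $n$ to one class modulo $q=W'\prod_l[d_l,e_l]$. This modulus is
coprime to $10$ and at most $X^\eta$, and it arises from at most $\tau(q)^{3k}$
pairs. Hence \eqref{BV1}, with $A$ large in terms of $k$, and Lemma \ref{Lwt} give
\begin{equation}\label{S1}
\sum_n\varpi(n)=(I_0+o(1))\frac{|\cN|\fB^k}{W'} .
\end{equation}

Now insert the factor $\lambda(L_i(n))$. By Theorem \ref{T3}(i) and the
inequality $R<X^{1/16}$, only the terms with $d_i=e_i=1$ survive. For these,
$L_i(n)$ lies in a reduced class modulo $q$. Theorem \ref{T3}(iii) and Lemma
\ref{Lwt} give
\[
\sum_n\lambda(L_i(n))\varpi(n)
=(J_i+o(1))\frac{\Theta_\lambda(h_i)\fB^{k+1}}{\phi(W')} .
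\]
Since $\phi(W)/W=\frac25\phi(W')/W'$, Theorem \ref{T3}(ii) shows that this equals
\begin{equation}\label{S2}
\big(\tfrac13\kappa\eta J_i+o(1)\big)\frac{|\cN|\fB^k}{W'} .
\end{equation}

We have $\lambda\le\rho$ and $\varpi\ge0$. So \eqref{kch}, \eqref{S1} and
\eqref{S2} yield
\[
\sum_n\Big(\sum_{i=1}^k\rho(L_i(n))-m\Big)\varpi(n)
\gg\frac{|\cN|\fB^k}{W'}\gg|\cA|X^{-o(1)} .
\]
The divisor bound gives $\varpi(n)\le X^{o(1)}$. Thus there are at least
$|\cA|X^{-o(1)}$ values $n\in\cN$ with $n\equiv v\md{W'}$ for which at least $m$
of the $L_i(n)$ are prime. These primes have $K$ digits and omit $a_0$. By the
choice of $v$, they are the only primes in $[10^jn,10^j(n+1))$, so the first $m$
of them are consecutive primes.

This gives at least $9^{K-o(K)}$ strings. There are at most $9^K$, because a
string is determined by its first member. \qed

\section{Proof of Theorem \ref{T2}}

For the first assertion, let $N$ be a large even integer. Choose $X=10^K$ with
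$X\le N/2<10X$, and put $L(n)=N-n$. For the second, put $N=2$ and $L(n)=n+2$, and
let $X$ be any large power of $10$. At least three of the digits $1,3,7,9$ belong
to $\cD$, and they are distinct modulo $5$. So there is an ending $h$ of length
$1$ such that $(L(n),10)=1$ for all $n\in\cA(h)$.

The function $\lambda$ takes negative values, so we write it as a difference. Let
$f_1=1_\cI\,\psi(\cdot,z)$ and $f_2=\lambda+C_1f_1$, where the absolute constant
$C_1$ is so large that $f_2\ge0$. Both functions are polyhedral and regular, so
Lemma \ref{Lmain} applies to them.

Let $y=X^{\eta/s}$, where $s$ is a large constant. If $p<y$ divides both $N$ and
$L(n)$, then $p\mid n$, and so $f_1(n)=f_2(n)=0$. For $p\nmid10N$, the condition
$p\mid L(n)$ puts $n$ in one reduced class modulo $p$. We thus have a sieve
problem of dimension one, with density $1/(p-1)$ and level $X^\eta$. The
fundamental lemma \cite[Lemma 6.3]{IK} gives, for $i=1,2$,
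\[
\sum_{n\in\cA(h)}f_i(n)\psi(L(n),y)
=\big(1+O(e^{-s})\big)\Theta_{f_i}(h)V+O(|\cA|\cL^{-3}),
\]
where the first implied constant is absolute and
\[
V=\prod_{\substack{p<y\\ p\nmid10N}}\Big(1-\frac1{p-1}\Big)\gg\cL^{-1}.
\]
Subtract $C_1$ times the case $i=1$ from the case $i=2$. By Lemma \ref{Lmain},
\[
\sum_{n\in\cA(h)}\lambda(n)\psi(L(n),y)
=\tfrac52\big(\kappa+O(e^{-s})+o(1)\big)\frac{|\cA(h)|V}{\cL}.
\]
This is $\gg|\cA|\cL^{-2}$ once $s$ is a sufficiently large absolute constant.
As $\lambda\le\rho$, there are $\gg|\cA|\cL^{-2}$ primes $p\in\cA(h)$ for which
$L(p)$ has no prime factor below $X^{\eta/s}$. Finally $1<L(p)<20X$, so $L(p)$ has
at most $s/\eta+1$ prime factors. \qed

\end{document}
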